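\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}{Notation}
\numberwithin{equation}{section}
\newcommand{\G}{\Gamma}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\leg}{length}
\DeclareMathOperator{\vol}{volume}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Psl}{PSL}

\title{Kleinian groups of Hausdorff dimension close to one split over cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The structure of Kleinian groups is well understood when the limit set has Hausdorff dimension less than one. We go past this threshold. We prove that there is a universal number $\lambda>1$, independent of the rank and of $n$, such that every finitely presented torsion-free non-elementary Kleinian group of $\Hy^n$ with limit set of Hausdorff dimension $<\lambda$ splits over a trivial or cyclic subgroup. Convex cocompact groups of dimension $<\lambda$ are therefore virtually built from trivial groups by such splittings, and their limit sets are never Sierpi\'nski carpets or Menger curves. For convex cocompact subgroups of $\Psl(2,\mathbb C)$ the same holds up to dimension $1.27$.
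\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main Theorem}

By a \emph{Kleinian group} we mean a discrete group $\G$ of isometries of hyperbolic space $\Hy^n$, $n\ge2$. Its limit set $\Lambda_\G$ consists of the points of $\partial\Hy^n$ at which an orbit accumulates. The group is \emph{non-elementary} if $\Lambda_\G$ has at least three points, and \emph{convex cocompact} if it acts cocompactly on the convex hull of $\Lambda_\G$. We write $\fD_\G$ for the Hausdorff dimension of $\Lambda_\G$ and $D_\G$ for the critical exponent. Non-elementary groups satisfy $D_\G\le\fD_\G$, with equality in the convex cocompact case \cite{BJ,Su1}.

Let $\cP$ be a family of subgroups of $\G$. A \emph{cyclic splitting of $\G$ relative to $\cP$} is an action of $\G$ on a simplicial tree, without inversions and without a global fixed point, in which every edge stabilizer is trivial or infinite cyclic and every member of $\cP$ fixes a vertex. A finitely generated group has one exactly when it is a nontrivial amalgam or an HNN extension over a trivial or infinite cyclic group, with the members of $\cP$ conjugate into the factors. When $\cP$ is empty we simply speak of a cyclic splitting.

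A small limit set forces a simple group. Hou \cite{Hou1} found a universal positive bound on $\fD_\G$ below which two-generator groups of $\Hy^3$ are classical Schottky groups, and later extended this to higher rank \cite{Hou2} and to higher dimensions \cite{Hou4}. The groups of $\Hy^3$ with $\fD_\G\le1$ were described by Canary--Taylor \cite{CT} and Bishop--Jones \cite{BJ}. For arbitrary $n$, Kapovich \cite{Ka} proved that finitely presented groups with $D_\G<1$ are virtually free. He also proved that the limit set of a geometrically finite group is a round circle if its topological and Hausdorff dimensions both equal one. Recently Liu--Wang \cite{LW} showed that finitely generated torsion-free groups with $D_\G<1$ are free and geometrically finite; see also Hou \cite{Hou3}.

Immediately above one there are many more groups. Canary, Minsky and Taylor \cite{CMT} showed that books of $I$-bundles have hyperbolic structures with $\fD_\G$ arbitrarily close to one; see also \cite{PS}. In the other direction, they showed that for an acylindrical $3$-manifold the infimum of $\fD_\G$ is greater than one. Mackay \cite{Ma} proved that a connected boundary of a hyperbolic group without local cut points has conformal dimension greater than one. These lower bounds depend on the group. For conformal dimension the dependence cannot be removed, since Bourdon's groups with Menger curve boundary have conformal dimension arbitrarily close to one \cite{Bou}. Our main result is that for Hausdorff dimension it can be removed.

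\begin{thm}\label{main}
There is a universal $\lambda>1$ with the following property. Let $n\ge2$, and let $\G$ be a finitely presented, torsion-free, non-elementary Kleinian group of $\Hy^n$ with $\fD_\G<\lambda$, or only $D_\G<\lambda$. Then $\G$ has a cyclic splitting.

More precisely, for every finite family $\cP$ of parabolic subgroups of $\G$, at least one of the following holds:
\begin{itemize}
\item[(a)] $\G$ has a cyclic splitting relative to $\cP$;
\item[(b)] $\G$ is the fundamental group of a compact surface, and every member of $\cP$ is conjugate into a boundary subgroup.
\end{itemize}
\end{thm}

For $n=3$ finite generation suffices, by Scott's core theorem. For convex cocompact groups of $\Hy^3$ we also obtain a numerical bound, by a different argument.

\begin{thm}\label{three}
A torsion-free non-elementary convex cocompact subgroup $\G$ of $\Psl(2,\mathbb C)$ with $\fD_\G\le1.27$ has a cyclic splitting.
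\end{thm}

The hypotheses pass to quasiconvex subgroups. So the theorems can be iterated, and they give a structure theorem.

\begin{cor}\label{structure}
Let $\G$ be a non-elementary convex cocompact Kleinian group of $\Hy^n$. Suppose that $\fD_\G<\lambda$, or that $\G\subset\Psl(2,\mathbb C)$ and $\fD_\G\le1.27$. Then:
\begin{itemize}
\item[(i)] every torsion-free subgroup of finite index in $\G$ is obtained from trivial groups by finitely many amalgamated products and HNN extensions over trivial or infinite cyclic subgroups;
\item[(ii)] $\Lambda_\G$ has conformal dimension at most one;
\item[(iii)] $\Lambda_\G$ is disconnected or has a local cut point. In particular it is neither a Sierpi\'nski carpet nor a Menger curve.
\end{itemize}
\end{cor}

We do not determine the best value of $\lambda$. It cannot exceed the dimension $1.3056\ldots$ of the Apollonian gasket \cite{Mc}. Indeed the gasket is the limit set of a torsion-free group that is acylindrical relative to its cusps, and for this group neither (a) nor (b) holds.

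The proof of Theorem \ref{main} has three main steps. Suppose that (a) and (b) both fail. We consider $2$-complexes in $M=\Hy^n/\G$ that carry $\G$, and we let $\cA$ be the infimum of their areas. Because $\G$ does not split, $\cA>0$.

In the first step we use the Patterson--Sullivan measures to define a self-map of $M$ and a function $\psi\ge0$. The function is small only at points from which the measure appears spread along a great circle. The map multiplies areas by at most $\frac14(1+D_\G)^2(1-\psi/6)$. Hence the average of $\psi$ over a nearly minimal complex is at most about $6(D_\G-1)$.

In the second step we show that the region where $\psi$ is small can be pushed onto a smooth surface in $M$, with universal bounds. So a nearly minimal complex consists of a surface and a remainder of small area, joined along a short graph.

In the last step we cut the surface along the boundary circles of a neighborhood of this graph. Since $\G$ does not split, it is carried by the remainder, once the null-homotopic circles are filled by disks. The disks have area at most the length of the circles. This gives $\cA\le c(D_\G-1)\cA$ with a universal $c$, and the theorem follows.

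The self-map is a projective variant of the natural map of Besson, Courtois and Gallot \cite{BCG}. Kapovich \cite{Ka} used the natural map to shrink cycles when it strictly contracts volume, whereas here it may expand area slightly. The surface is constructed as in manifold fitting \cite{FMN}, and the cutting argument is in the spirit of Dunwoody's tracks \cite{Du}. The proof of Theorem \ref{three} refines Canary's test function argument \cite{Ca} and combines it with the volume bounds of \cite{AST,Mi}.

The paper is arranged as follows. Section 2 fixes notation. In Section 3 we define carriers and show that $\cA=0$ forces a splitting. Sections 4, 5 and 6 contain the three steps above. Theorem \ref{three} is proved in Section 7. In Section 8 we prove Theorem \ref{main} and Corollary \ref{structure}.

\section{Notations}

In Sections 3--6, $\G$ is a finitely presented, torsion-free, non-elementary Kleinian group of $\Hy^n$ with $D_\G\le2$, and $\cP$ is a finite family of parabolic subgroups.

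\begin{nota}\mbox{}
\begin{itemize}
\item $M=\Hy^n/\G$ and $D=D_\G$. Invariant objects on $\Hy^n$ and their quotients on $M$ have the same name.
\item A subgroup is \emph{parabolic} if its limit set is one point. Such a subgroup is finitely generated. Every nontrivial element of $\G$ lies in a unique maximal elementary subgroup, which is its own normalizer.
\item The pair $(\G,\cP)$ is \emph{rigid} if neither (a) nor (b) of Theorem \ref{main} holds.
\item We view $\Hy^n$ as the upper sheet of $\ip xx=-1$ in Minkowski space. Norms of linear maps are operator norms, and $v\otimes v$ is the map $w\mapsto\ip vw v$.
\item A constant is \emph{universal} if it depends on none of $n$, $\G$, $\cP$. The constants implied by $O(\cdot)$ are universal.
\end{itemize}
\end{nota}

\begin{nota}\mbox{}
\begin{itemize}
\item A \emph{complex} is a finite cell complex made of vertices, edges and affine triangles, with sides attached to edges by affine homeomorphisms. A \emph{graph} is a complex without triangles.
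\item A map from a graph to a complex is \emph{edge-preserving} if it sends vertices to vertices and each edge affinely onto an edge.
\item A map $u:K\to M$ from a complex is \emph{smooth} if it is smooth on each closed cell. We write $dA$ for the area element pulled back by $u$, and $\area(u)=\int_KdA$. Areas and lengths are counted with multiplicity.
\item Let $u:K\to M$ be continuous. Lift each cell to $\Hy^n$, and let $x_i$ be the images of its vertices. The \emph{straightening} of $u$ sends the point with barycentric coordinates $(t_i)$ to the point of $\Hy^n$ on the ray through $\sum t_ix_i$. It is smooth, and it is homotopic to $u$ relative to the vertices. A map equal to its straightening is \emph{straight}.
\end{itemize}
\end{nota}

\section{Carriers and Group Actions on Trees}

We begin with two elementary lemmas on straight maps.

\begin{lem}\label{straight}
Straightening does not increase the length of any edge. The area of a straight triangle is at most the length of any one of its sides. If $u$ is smooth, the areas of its straightenings on the iterated midpoint subdivisions of $K$ converge to $\area(u)$.
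\end{lem}
\begin{proof}
The first statement is clear. In polar coordinates $(r,\theta)$ about a vertex, a geodesic triangle has area $\int(\cosh r-1)\,d\theta$, while the opposite side has length at least $\int\sinh r\,d\theta$. This gives the second statement. Under midpoint subdivision the triangles of a cell keep their shape, so the straightenings converge to $u$ uniformly together with their first derivatives. This gives the third.
\end{proof}

\begin{lem}\label{attach}
Let $u:K\to M$ be straight, and let $g:G\to K$ be an edge-preserving map of a connected graph. Put $\ell=\leg(u\circ g)$, and let $H$ be the image of $\pi_1G$ in $\G$.
\begin{itemize}
\item[(i)] If $H$ is trivial, then $u$ extends to a straight map over the cone on $G$, attached along $g$. The cone has area at most $\ell$.
\item[(ii)] If $H$ is parabolic and $\epsilon>0$, then $u$ extends to a straight map over $G\times[0,1]$, attached along $g$ at $G\times\{0\}$. The free end has length less than $\epsilon$, and the cylinder has area at most $\ell+\epsilon$.
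\end{itemize}
\end{lem}
\begin{proof}
In (i), extend $u$ continuously and straighten. Each new triangle has a side in $G$, so Lemma \ref{straight} applies.

In (ii), lift $u\circ g$ to an $H$-equivariant map into the upper half-space, with $H$ fixing $\infty$. Move all vertices vertically to a common large height. This is equivariant, and the distance between adjacent vertices tends to zero as the height grows. Divide each square of the cylinder by a diagonal, and extend by straight triangles. One triangle of each square has a side at the bottom, and the other has a side at the top. Now apply Lemma \ref{straight}.
\end{proof}

\begin{defn}\label{carrier}
A \emph{carrier} is a triple $(K,L,u)$, where $K$ is a connected complex, $L\subset K$ is a possibly empty or disconnected subgraph, and $u:K\to M$ is smooth. We require an action of $\G$ on the universal cover $\tilde K$ by deck transformations, such that
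\begin{itemize}
\item[(i)] some lift $\tilde u:\tilde K\to\Hy^n$ is $\G$-equivariant;
\item[(ii)] each $P\in\cP$ preserves a component of the preimage of $L$ in $\tilde K$.
\end{itemize}
\end{defn}

Condition (i) says that $u_*:\pi_1K\to\G$ has a right inverse. It need not be an isomorphism. Both conditions depend only on the homotopy class of $u$. We define
\[
\cA=\inf\ \liminf_{i\to\infty}\ \area(u_i),
\]
where the infimum is over all sequences of carriers $(K_i,L_i,u_i)$ such that $\leg(u_i|L_i)\to0$.

The number $\cA$ is finite. To see this, take a straight map from a finite presentation complex of $\G$. For each $P\in\cP$, apply Lemma \ref{attach}(ii) to a subdivided rose representing generators of $P$, and let $L$ be the union of the free ends. By a diagonal argument there is a sequence of carriers with $\leg(u_i|L_i)\to0$ and $\area(u_i)\to\cA$. We call it a \emph{minimizing sequence}.

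We will use the following case of the inequality between Hausdorff content and Uryson width.

\begin{thm}[\cite{LLNR,Pa}]\label{width}
For every $R>0$ there is $a>0$ such that every compact metric space of two-dimensional Hausdorff measure less than $a$ has a continuous map to a one-dimensional simplicial complex with all fibers of diameter at most $R$.
\end{thm}

\begin{prop}\label{zero}
If $\cA=0$, then $\G$ has a cyclic splitting relative to $\cP$, with trivial edge stabilizers.
\end{prop}
\begin{proof}
By the Margulis lemma there is $\epsilon=\epsilon(n)>0$ such that the loops in any $\epsilon$-ball of $M$ generate an elementary subgroup. Let $a$ be given by Theorem \ref{width} for $R=\epsilon/4$. Choose a carrier with $\area(u)<a$ and $\leg(u|L)<\epsilon/4$.

Give $u(K)$ the distance of $M$, and pass to the quotient metric space in which the image of each component of $L$ is collapsed to a point. Distances do not increase, and they decrease by at most $\leg(u|L)$. The quotient has two-dimensional measure less than $a$. So there is a continuous map $p$ from $K$ to a one-dimensional complex, constant on each component of $L$, such that $u$ sends each fiber of $p$ to a set of diameter less than $\epsilon/2$.

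Pull back by $p$ a sufficiently fine open cover of multiplicity at most two. We obtain a finite open cover $\{O_j\}$ of $K$ of multiplicity at most two. Each $u(O_j)$ lies in an $\epsilon$-ball, and each component of $L$ lies in some $O_j$.

The components of the preimages of the $O_j$ cover $\tilde K$ with multiplicity at most two. They are connected and $\tilde K$ is simply connected, so their nerve is a tree. The group $\G$ acts on it, without inversions since the index $j$ is preserved. Each $P\in\cP$ fixes a vertex by Definition \ref{carrier}(ii). By Definition \ref{carrier}(i), the stabilizer of a vertex preserves a component of the preimage in $\Hy^n$ of an $\epsilon$-ball of $M$. Hence it is elementary.

Now collapse all edges with nontrivial stabilizer. The vertex stabilizers of a collapsed subtree all lie in one maximal elementary subgroup. The stabilizer of the subtree normalizes this subgroup, and so lies in it. The new tree therefore has trivial edge stabilizers and elementary vertex stabilizers. There is no global fixed point because $\G$ is non-elementary.
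\end{proof}

\section{Area, Measures and Hausdorff Dimension}

In this section we bound the average of a function $\psi$ over a minimizing sequence in terms of $D-1$.

For $x\in\Hy^n$ and $\xi\in\partial\Hy^n$, let $e=e(x,\xi)$ be the unit vector at $x$ pointing to $\xi$. Thus $e=-\nabla B_\xi$, where $B_\xi$ is the Busemann function vanishing at a base point $o$, and $\nabla_we=-w+\ip ewe$. Let $(\mu_x)$ be a Patterson--Sullivan density \cite{Su1}. This is an equivariant family of finite measures with support $\Lambda_\G$, satisfying $d\mu_x=\exp(-DB_\xi(x))\,d\mu_o$. Let $\nu_x$ be $\mu_x$ divided by its total mass. We set
\[
v(x)=\int e\,d\nu_x,\qquad Q(x)=\int e\otimes e\,d\nu_x-v\otimes v .
\]
These are smooth and $\G$-invariant. The operator $Q$ is a covariance, so it has eigenvalues $q_1\ge q_2\ge\dots\ge q_n\ge0$, and $\sum q_i=1-|v|^2$. Also $|v|<1$, because $\nu_x$ is not a point mass. Define
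\begin{equation}\label{psi}
\psi=1-4\tr(Q^2-Q^3)=|v|^2+\sum_iq_i(1-2q_i)^2 .
\end{equation}
The two expressions show that $\psi$ is smooth and that $0\le\psi\le1$.

\begin{lem}\label{deriv}
We have $\|\nabla Q\|\le10$, $|\nabla\psi|\le80$, and
\begin{equation}\label{dv}
\nabla_wv=-w+(1+D)Qw+\ip vwv .
\end{equation}
\end{lem}
\begin{proof}
For a smooth tensor field $T(x,\xi)$,
\[
\nabla_w\int T\,d\nu_x=\int\nabla_wT\,d\nu_x+D\int\ip{e-v}w\,T\,d\nu_x .
\]
Put $H=\int e\otimes e\,d\nu_x$. Taking $T=e$ gives $\nabla v=-1+H+DQ$, which is \eqref{dv}. Since $0\le Q\le H\le1$ and $D\le2$, we get $\|\nabla v\|\le2$. Taking $T=e\otimes e$ gives $\|\nabla H\|\le2+2D\le6$. Hence $\|\nabla Q\|\le10$. Finally, for a unit vector $w$,
\[
|\nabla_w\psi|=4\,|\tr(Q(2-3Q)\nabla_wQ)|\le4\cdot\tr Q\cdot2\cdot10\le80 .\qedhere
\]
\end{proof}

\begin{lem}\label{plane}
At a point where $\psi<1/100$, the eigenvalues $q_1,q_2$ lie in $[0.4,0.6]$ and the others are at most $4\psi$. On this set the orthogonal projection $\Pi$ onto the sum of the first two eigenspaces is smooth, and $\|\nabla\Pi\|=O(1)$.
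\end{lem}
\begin{proof}
By \eqref{psi}, the eigenvalues that are at most $1/4$ have sum at most $4\psi$, and each of the others is within $\sqrt\psi<0.1$ of $1/2$. Since $1-\psi\le\sum q_i\le1$, there are exactly two of the latter. Now $\Pi=\frac1{2\pi i}\oint(z-Q)^{-1}dz$ over the circle $|z-\frac12|=\frac14$, which stays at distance at least $0.15$ from the spectrum. Differentiate and use Lemma \ref{deriv}.
\end{proof}

Put $\rho=(1-|v|^2)^{1/2}$. Regarding $v(x)$ as a vector of Minkowski space, define
\[
F(x)=\frac{x+v(x)}{\rho(x)}\in\Hy^n .
\]
This map is smooth and $\G$-equivariant. It descends to a map of $M$, which is homotopic to the identity along geodesics.

\begin{prop}\label{jac}
We have $\|dF\|\le3$ and
\[
\|\Lambda^2dF\|\le\Bigl(\frac{1+D}2\Bigr)^2\Bigl(1-\frac\psi6\Bigr).
\]
\end{prop}
\begin{proof}
Let $p=x+v$, so that $\ip pp=-\rho^2$. The derivative of $v$ in Minkowski space is $\partial_wv=\nabla_wv+\ip vwx$. By \eqref{dv},
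\[
\partial_wp=(1+D)Qw+\ip vwp .
\]
Therefore $dF=(1+D)\,TQ$, where $Tz$ is $\rho^{-1}$ times the orthogonal projection of $z\in T_x\Hy^n$ to $p^\perp$. That projection is $z+\rho^{-2}\ip zvp$, and so
\[
|Tz|^2=\rho^{-2}\bigl(|z|^2+\rho^{-2}\ip zv^2\bigr).
\]
Thus $T$ has one singular value equal to $\rho^{-2}$, and the others equal $\rho^{-1}$. Since $q_1\le\rho^2$, we get $\|dF\|\le1+D\le3$. With $m=4q_1q_2$ we also get
\[
\|\Lambda^2dF\|\le\Bigl(\frac{1+D}2\Bigr)^2\frac m{\rho^3}.
\]
Now $1\ge\rho^2\ge q_1+q_2\ge m^{1/2}$. This gives $m/\rho^3\le m^{1/4}$. It also gives
\[
1-\psi\ge4q_1^2(1-q_1)+4q_2^2(1-q_2)\ge(q_1+q_2)\,m\ge m^{3/2}.
\]
Hence $m/\rho^3\le(1-\psi)^{1/6}\le1-\psi/6$.
\end{proof}

\begin{cor}\label{average}
If $\cA>0$, then $D\ge1$, and every minimizing sequence satisfies
\[
\limsup_{i\to\infty}\int_{K_i}\psi\circ u_i\,dA\le6(D-1)\cA .
\]
\end{cor}
\begin{proof}
Let $b$ be the upper limit. The triples $(K_i,L_i,F\circ u_i)$ are carriers, and $\leg(F\circ u_i|L_i)\to0$. By Proposition \ref{jac} and the definition of $\cA$,
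\[
\cA\le\Bigl(\frac{1+D}2\Bigr)^2\Bigl(\cA-\frac b6\Bigr).
\]
Since $b\ge0$, this forces $D\ge1$. Then
\[
\frac b6\le\frac{(D-1)(D+3)}{(1+D)^2}\,\cA\le(D-1)\cA .\qedhere
\]
\end{proof}

\section{A Surface in the Region of Small $\psi$}

\begin{prop}\label{surface}
There is a universal $r>0$ for which the following exist: a smooth embedded surface $S\subset M$ without boundary, and a smooth map
\[
\pi:\{x\in M:\psi(x)<r^2\}\longrightarrow S
\]
which satisfies $\|d\pi\|\le2$ and is homotopic in $M$ to the inclusion. The surface may be empty, disconnected or noncompact.
\end{prop}
\begin{proof}
We work in $\Hy^n$. On $\{\psi<1/100\}$ let $W=(1-\Pi)v$. This is a section of the bundle $\ker\Pi$, which has rank $n-2$. By \eqref{dv},
\[
\nabla_wW=-(1-\Pi)w+(1+D)(1-\Pi)Qw+\ip vwW-(\nabla_w\Pi)v .
\]
Lemma \ref{plane} and the inequality $|v|^2\le\psi$ give
\begin{equation}\label{dW}
|W|\le\sqrt\psi,\qquad\|\nabla W+(1-\Pi)\|=O(\sqrt\psi).
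\end{equation}

Let $r<1/20000$ be a small universal number. It is restricted finitely many times below. Put $U=\{\psi<r^2\}$ and $U'=\{\psi<200r\}$. Since $|\nabla\psi|\le80$, the closed $2r$-ball about any point of $U$ lies in $U'$. Define
\[
S=\{y\in U':W(y)=0\}.
\]
By \eqref{dW}, for small $r$ the section $W$ is transverse to the zero section of $\ker\Pi$ over $U'$. So $S$ is a smooth $\G$-invariant surface.

Fix $x\in U$. For $z\in\ker\Pi_x$ with $|z|\le2r$, let $y=\exp_xz$, and identify $T_y\Hy^n$ with $T_x\Hy^n$ by parallel transport along $[x,y]$. Under this identification $d\exp_x=1+O(r)$ and $\Pi_y=\Pi_x+O(r)$. Moreover the ordinary derivative of $W$ differs from its covariant derivative by $O(r)|W|$. Consider the map into $\ker\Pi_x$ given by
\[
\Phi(z)=z+(1-\Pi_x)W(\exp_xz).
\]
By \eqref{dW} we have $|\Phi(0)|<r$ and $\|d\Phi\|=O(\sqrt r)$. For small $r$ this gives $\|d\Phi\|\le1/2$. So $\Phi$ is a contraction of the closed $2r$-ball into its interior. Let $z(x)$ be its unique fixed point, and set $\pi(x)=\exp_xz(x)$.

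With $y=\pi(x)$, the map $1-\Pi_x$ is injective on $\ker\Pi_y$. Hence $W(y)=0$, that is, $\pi(x)\in S$. The map $\pi$ is smooth by the implicit function theorem and equivariant by uniqueness. It is equivariantly homotopic to the inclusion along geodesics.

It remains to bound $d\pi$. Let $x$ move with velocity $\dot x$, and let $\dot y$ be the velocity of $y=\pi(x)$. The covariant derivative of $z=\exp_x^{-1}y$ is $\dot y-\dot x+O(r)(|\dot x|+|\dot y|)$. Differentiating $\Pi_xz=0$ therefore gives
\[
|\Pi_y\dot y|\le|\dot x|+O(r)(|\dot x|+|\dot y|).
\]
Differentiating $W(y)=0$ and using \eqref{dW} gives $|(1-\Pi_y)\dot y|=O(\sqrt r)|\dot y|$. For small $r$ these two estimates imply $|\dot y|\le2|\dot x|$. Finally, divide by $\G$.
\end{proof}

\section{Carriers of Rigid Groups}

We now show that a rigid group does not need the part of a carrier on which $\psi$ is small.

\begin{prop}\label{cut}
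There is a universal $c_0>0$ with the following property. Suppose that $(\G,\cP)$ is rigid. For every carrier $(K,L,u)$ and every $\epsilon>0$ there is a carrier $(K',L',u')$ with
\begin{align*}
\leg(u'|L')&\le\leg(u|L)+\epsilon,\\
\area(u')&\le c_0\Bigl(\int_K\psi\circ u\,dA+\leg(u|L)\Bigr)+\epsilon .
\end{align*}
\end{prop}
\begin{proof}
Put $b=\int_K\psi\circ u\,dA$. Let $r,S,\pi$ be as in Proposition \ref{surface}. We make errors of size $O(\epsilon)$, which is enough since $\epsilon$ is arbitrary.

\medskip\noindent\emph{Step 1. Dividing the carrier.}
Take a fine midpoint subdivision of $K$, and let $h$ be the function that is affine on its cells and agrees with $\psi\circ u$ at its vertices. As the mesh tends to zero, $h$ and its first derivatives converge uniformly to those of $\psi\circ u$. In particular we may assume $|h-\psi\circ u|<r^2/4$. Then $\psi\circ u>r^2/4$ on $\{h\ge r^2/2\}$, so this set has area at most $4b/r^2$.

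Let $J=(r^2/2,3r^2/4)$. By the coarea formula,
\[
\int_J\leg(u|\{h=t\})\,dt=\int_{h^{-1}(J)}|dh\wedge du| .
\]
Pointwise we have $|d(\psi\circ u)\wedge du|\le|\nabla\psi|\,dA\le80\,dA$. So for a fine enough subdivision the right side is at most $320b/r^2+\epsilon$. Choose $t\in J$, not a value of $h$ at a vertex, with $\leg(u|\{h=t\})=O(b+\epsilon)$. After a further subdivision the sets
\[
K_0=\{h\ge t\}\cup L,\qquad K_1=\{h\le t\},\qquad G=K_0\cap K_1
\]
are subcomplexes, and $G$ is a graph. With $\ell=\leg(u|G)$ we have
\begin{equation}\label{small}
\area(u|K_0)=O(b),\qquad\ell\le O(b+\epsilon)+\leg(u|L).
\end{equation}
Also $\psi\circ u<r^2$ on $K_1$, so $\pi\circ u$ is defined there.

\medskip\noindent\emph{Step 2. Replacing $K_1$ by the surface.}
The map $\pi\circ u|G$ has length at most $2\ell$. Homotope it in $S$ to a map $g$ of length at most $2\ell+\epsilon$ whose edges, after subdivision, are short nonconstant geodesic segments of $S$. The image $Y=g(G)$ is a finite graph embedded in $S$. After subdividing again and reparametrizing, $g:G\to Y$ is edge-preserving. We have
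\begin{equation}\label{Y}
\leg(Y)\le\leg(g)\le2\ell+\epsilon .
\end{equation}
By homotopy extension, $g$ extends to a map $f:K_1\to S$ homotopic to $\pi\circ u$. Let $u_s:K_1\to M$, $0\le s\le1$, be a homotopy from $u|K_1$ to $f$.

Form the space
\[
X_0=K_0\cup\bigl(G\times[0,1]\bigr)\cup S,
\]
where $G\times\{0\}$ is glued to $K_0$ by the inclusion and $G\times\{1\}$ is glued to $S$ by $g$. Define $w:X_0\to M$ to be $u$ on $K_0$, the map $(x,s)\mapsto u_s(x)$ on $G\times[0,1]$, and the inclusion on $S$. The complex $K$ is homotopy equivalent to the double mapping cylinder $K_0\cup(G\times[0,1])\cup K_1$, by an equivalence that is the identity on $L$. The double mapping cylinder maps to $X_0$ by using $f$ on $K_1$. In this way $u$ factors up to homotopy as $K\to X_0\to M$, and $L$ is sent identically to $L\subset K_0$. We discard the components of $X_0$ that do not meet the image of $K$.

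\medskip\noindent\emph{Step 3. A graph of spaces.}
Let $V$ be a closed regular neighborhood of $Y$ in $S$. Its boundary is a finite union of circles. Under the retraction $V\to Y$ they become closed edge paths, which together traverse every edge of $Y$ twice. Attach a disk to $X_0$ along each circle $c\subset\partial V$ for which $w|c$ is null-homotopic in $M$. Call the result $X$, and extend $w$ over $X$. Let $E_c$ be this disk if there is one, and let $E_c=c$ otherwise. Since $\G$ is torsion-free, $\pi_1E_c$ injects into $\G$ in both cases.

The sets $E_c$ divide $X$ into vertex spaces of two types:
\begin{itemize}
\item[(I)] components of $K_0\cup(G\times[0,1])\cup V$, with the adjacent disks attached;
\item[(II)] components of the closure of $S-V$, with the adjacent disks attached. These are surfaces, and their boundary circles are the adjacent $c$ with $E_c=c$.
\end{itemize}
Each $E_c$ lies in one vertex space of each type. It is $\pi_1$-injective in both, because it is $\pi_1$-injective in $M$. Thus $X$ is a graph of spaces \cite{SW}. Its universal cover $\tilde X$ is a union of universal covers of vertex spaces, arranged along the Bass--Serre tree $\mathcal T$.

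Through the map $K\to X$, the group $\G$ acts on $\tilde X$ by deck transformations, and a lift $\tilde w:\tilde X\to\Hy^n$ is equivariant. In particular the action is free. The edge stabilizers of $\G$ in $\mathcal T$ are trivial or infinite cyclic. Each $P\in\cP$ preserves a component of the preimage of $L$ in $\tilde X$, and hence fixes the vertex $\tau_P$ of type (I) which contains that component.

Since alternative (a) fails, $\G$ fixes a vertex $\tau$ of $\mathcal T$. Let $Z$ be the corresponding vertex space, and let $\tilde Z\subset\tilde X$ be the corresponding $\G$-invariant copy of its universal cover. If $\tau_P\ne\tau$, then $P$ fixes the first edge of the path from $\tau$ to $\tau_P$. As $P$ is nontrivial, we conclude:
\begin{itemize}
\item[$(*)$] if $\tau_P\ne\tau$, then $P$ preserves a line in $\tilde Z$ covering a circle $c=E_c$.
\end{itemize}
By the equivariance of $\tilde w$, a power of the loop $w|c$ in $(*)$ represents a parabolic element. So $w|c$ itself represents a parabolic element.

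Suppose that $\tau$ has type (II). Then $\tilde Z/\G$ is a surface with fundamental group $\G$. By $(*)$, every $P\in\cP$ is carried by one of its boundary circles. Since $\G$ is finitely generated, the surface has a compact core containing these finitely many circles. This is alternative (b), which is excluded. Hence $\tau$ has type (I).

\medskip\noindent\emph{Step 4. The new carrier.}
Retract $V$ to $Y$. Then $Z$ is homotopy equivalent to a component $Z_0$ of
\[
K_0\cup\bigl(G\times[0,1]\bigr)\cup Y,
\]
with disks attached along those boundary paths of $V$ in $Z_0$ that are null-homotopic in $M$. Constant boundary paths may be ignored, as their disks do not affect the fundamental group.

Apply many midpoint subdivisions to $K_0$, $G$ and $Y$. Divide $G\times[0,1]$ into one square for each edge of $G$, and each square into two triangles. Straighten $w$ on $Z_0$. By Lemma \ref{straight}, the part in $K_0$ has area at most $\area(u|K_0)+\epsilon$, and the cylinder has area at most $\ell+\leg(g)$. No edge becomes longer.

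Fill the null-homotopic boundary paths by the cones of Lemma \ref{attach}(i). Along the parabolic boundary paths attach the cylinders of Lemma \ref{attach}(ii), with free ends of total length less than $\epsilon$. These attachments add area at most $2\leg(Y)+\epsilon$. Let $u':K'\to M$ be the result, and let $L'$ be the union of $L\cap Z_0$ and the free ends.

The cylinders do not change the homotopy type. So $\pi_1K'=\pi_1Z$, compatibly with the maps to $M$, and the action of $\G$ on $\tilde Z$ gives condition (i) of Definition \ref{carrier}. If $\tau_P=\tau$, then $P$ preserves a component of the preimage of $L\cap Z_0$. If $\tau_P\ne\tau$, then by $(*)$ it preserves a lift of one of the new cylinders, and hence the free end of that lift. Thus $(K',L',u')$ is a carrier, and $\leg(u'|L')\le\leg(u|L)+\epsilon$. Finally, by \eqref{Y},
\[
\area(u')\le\area(u|K_0)+7\ell+5\epsilon .
\]
Together with \eqref{small} this proves the proposition.
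\end{proof}

\section{An Explicit Bound in Dimension Three}

In this section $\G\subset\Psl(2,\mathbb C)$ and $M=\Hy^3/\G$. Let $\lambda_0(M)$ be the bottom of the spectrum of the Laplacian. It equals $D_\G(2-D_\G)$ if $D_\G\ge1$, and it equals $1$ otherwise \cite{Su2}.

\begin{lem}\label{test}
Let $N\subset M$ be a compact smooth $3$-dimensional submanifold whose boundary is a minimal surface. If $0<s<1$ and
\[
(1-s^2)\vol(N)>s\,\area(\partial N),
\]
then $D_\G>1+s$.
\end{lem}
\begin{proof}
Let $h(t)=e^{-st}/\cosh t$. Then $h(0)=1$, $h'(0)=-s$, $h'<0$, and
\[
h''+2\tanh t\;h'+(1-s^2)h=0 .
\]
Consider the outward normal geodesic from a point of $\partial N$ with principal curvatures $\pm k$. Let $R\le\infty$ be the time up to which it realizes the distance to $N$. For $t<R$ the normal exponential map has Jacobian $j(t)=\cosh^2t-k^2\sinh^2t>0$. Hence $j\le\cosh^2t$ and $j'/j\le2\tanh t$. Integration by parts gives
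\[
\int_0^R\bigl(h'^2-(1-s^2)h^2\bigr)j\,dt
=\bigl[hh'j\bigr]_0^R-\int_0^R\Bigl(h''+\frac{j'}jh'+(1-s^2)h\Bigr)hj\,dt\le s .
\]
The function $\varphi(x)=h(\operatorname{dist}(x,N))$ is Lipschitz, and both $\varphi$ and $\nabla\varphi$ are square integrable. The normal segments above cover $M-N$ exactly once, up to a null set. Therefore
\[
\int_M\bigl(|\nabla\varphi|^2-(1-s^2)\varphi^2\bigr)\le s\,\area(\partial N)-(1-s^2)\vol(N)<0 .
\]
So $\lambda_0(M)<1-s^2$, which means that $D_\G>1+s$.
\end{proof}

We need two volume estimates. Let $N$ be a compact orientable $3$-manifold that admits a hyperbolic metric with nonempty totally geodesic boundary, and let $V_0(N)$ be the volume of that metric.
\begin{itemize}
\item Agol, Storm and Thurston \cite{AST}: every hyperbolic metric on $N$ with minimal boundary has volume at least $V_0(N)$.
\item Miyamoto \cite{Mi}: $V_0(N)\ge\frac12v_8|\chi(\partial N)|$, where $v_8=3.6638\ldots$ is the volume of the regular ideal octahedron.
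\end{itemize}

\begin{proof}[Proof of Theorem \ref{three}]
Suppose that $\G$ has no cyclic splitting. We show that $D_\G>1.27$. If $M$ is closed, then $D_\G=2$. Otherwise let $\bar M\subset M$ be a compact neighborhood of the convex core with smooth strictly convex boundary. A compressing disk or an essential annulus in $\bar M$ would give a cyclic splitting. So $\bar M$ has incompressible boundary and is acylindrical, and in particular it is not an $I$-bundle. By Thurston's hyperbolization theorem it admits a hyperbolic metric with totally geodesic boundary.

Each component of $\partial\bar M$ is homotopic to a least area surface in $\bar M$. By Freedman, Hass and Scott \cite{FHS}, these surfaces are embedded and pairwise disjoint, unless one of them double covers a one-sided surface or two of them coincide. Either exception would make $\bar M$ an $I$-bundle. The surfaces are therefore parallel to the boundary, and they bound a submanifold $N$ homeomorphic to $\bar M$.

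By the Gauss equation $\partial N$ has curvature at most $-1$, so $\area(\partial N)\le2\pi|\chi(\partial N)|$. The two volume estimates give
\[
\frac{\vol(N)}{\area(\partial N)}\ge\frac{v_8}{4\pi}>0.2915 .
\]
Since $(1-0.27^2)\cdot0.2915>0.27$, Lemma \ref{test} applies with $s=0.27$.
\end{proof}

\section{Proof of Main Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c_0$ be the constant of Proposition \ref{cut}, and set
\[
\lambda=\min\Bigl\{2,\ 1+\frac1{6c_0}\Bigr\}.
\]
Suppose that $D=D_\G<\lambda$ and that $(\G,\cP)$ is rigid. Then $0<\cA<\infty$ by Proposition \ref{zero}. Take a minimizing sequence $(K_i,L_i,u_i)$, and apply Proposition \ref{cut} to its $i$th term with $\epsilon=1/i$. The new carriers satisfy $\leg(u_i'|L_i')\to0$. By Corollary \ref{average},
\[
\cA\le\liminf_{i\to\infty}\area(u_i')\le6c_0(D-1)\cA<\cA .
\]
This contradiction shows that (a) or (b) holds.

For the first assertion take $\cP$ empty. In case (b) the non-elementary group $\G$ is free of rank at least two, or it is the group of a closed surface of negative Euler characteristic. Both kinds of group have cyclic splittings.
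\end{proof}

\begin{proof}[Proof of Corollary \ref{structure}]
Let $\G'$ be a torsion-free subgroup of finite index in $\G$. One exists by Selberg's lemma. It is a hyperbolic group, and its boundary is quasisymmetric to $\Lambda_{\G'}=\Lambda_\G$.

By strong accessibility \cite{LT}, a torsion-free hyperbolic group has a finite hierarchy of cyclic splittings in which each terminal group is trivial, cyclic, a surface group, or a group with no cyclic splitting. The vertex groups of a cyclic splitting of a hyperbolic group are quasiconvex \cite{Bow}. So every group in the hierarchy of $\G'$ is convex cocompact and finitely presented, and its limit set has dimension at most $\fD_\G$. By Theorem \ref{main} or Theorem \ref{three}, each terminal group is trivial, cyclic or a surface group. Cyclic groups and these surface groups are themselves obtained from trivial groups by finitely many cyclic splittings. This proves (i).

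Carrasco and Mackay \cite{CM} proved that if a hyperbolic group splits over elementary subgroups, then the Ahlfors regular conformal dimension of its boundary is at most the maximum of $1$ and the corresponding dimensions of the vertex groups. Induction along the hierarchy gives (ii).

Finally, $\G'$ has a cyclic splitting. If $\Lambda_\G$ is connected, then $\G'$ is one-ended, so the edge groups are infinite cyclic. Their fixed points are then local cut points of $\Lambda_\G$ \cite{Bow}. This proves (iii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AST} I. Agol, P. Storm, W. Thurston, \emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, with an appendix by N. Dunfield, J. Amer. Math. Soc. 20 (2007).
\bibitem{BCG} G. Besson, G. Courtois, S. Gallot, \emph{Lemme de Schwarz r\'eel et applications g\'eom\'etriques}, Acta Math. 183 (1999).
\bibitem{BJ} C. Bishop, P. Jones, \emph{Hausdorff dimension and Kleinian groups}, Acta Math. 179 (1997).
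\bibitem{Bou} M. Bourdon, \emph{Immeubles hyperboliques, dimension conforme et rigidit\'e de Mostow}, Geom. Funct. Anal. 7 (1997).
\bibitem{Bow} B. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. 180 (1998).
\bibitem{Ca} R. Canary, \emph{On the Laplacian and the geometry of hyperbolic 3-manifolds}, J. Differential Geom. 36 (1992).
\bibitem{CMT} R. Canary, Y. Minsky, E. Taylor, \emph{Spectral theory, Hausdorff dimension and the topology of hyperbolic 3-manifolds}, J. Geom. Anal. 9 (1999).
\bibitem{CT} R. Canary, E. Taylor, \emph{Kleinian groups with small limit sets}, Duke Math. J. 73 (1994).
\bibitem{CM} M. Carrasco, J. Mackay, \emph{Conformal dimension of hyperbolic groups that split over elementary subgroups}, Invent. Math. 227 (2022).
\bibitem{Du} M. Dunwoody, \emph{The accessibility of finitely presented groups}, Invent. Math. 81 (1985).
\bibitem{FMN} C. Fefferman, S. Mitter, H. Narayanan, \emph{Testing the manifold hypothesis}, J. Amer. Math. Soc. 29 (2016).
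\bibitem{FHS} M. Freedman, J. Hass, P. Scott, \emph{Least area incompressible surfaces in 3-manifolds}, Invent. Math. 71 (1983).
\bibitem{Hou1} Y. Hou, \emph{Kleinian groups of small Hausdorff dimension are classical Schottky groups. I}, Geom. Topol. 14 (2010).
\bibitem{Hou2} Y. Hou, \emph{All finitely generated Kleinian groups of small Hausdorff dimension are classical Schottky groups}, Math. Z. 294 (2020).
\bibitem{Hou3} Y. Hou, \emph{Accessible CAT$(-1)$ groups of critical exponent less than one}, arXiv:2609.00557.
\bibitem{Hou4} Y. Hou, \emph{Higher dimensional Kleinian groups of small Hausdorff dimension are classical Schottky groups II}, arXiv:2611.03335.
\bibitem{Ka} M. Kapovich, \emph{Homological dimension and critical exponent of Kleinian groups}, Geom. Funct. Anal. 18 (2009).
\bibitem{LLNR} Y. Liokumovich, B. Lishak, A. Nabutovsky, R. Rotman, \emph{Filling metric spaces}, Duke Math. J. 171 (2022).
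\bibitem{LW} B. Liu, S. Wang, \emph{Actions on CAT$(-1)$ spaces with critical exponent less than 1}, arXiv:2608.18906.
\bibitem{LT} L. Louder, N. Touikan, \emph{Strong accessibility for finitely presented groups}, Geom. Topol. 21 (2017).
\bibitem{Ma} J. Mackay, \emph{Spaces and groups with conformal dimension greater than one}, Duke Math. J. 153 (2010).
\bibitem{Mc} C. McMullen, \emph{Hausdorff dimension and conformal dynamics III: computation of dimension}, Amer. J. Math. 120 (1998).
\bibitem{Mi} Y. Miyamoto, \emph{Volumes of hyperbolic manifolds with geodesic boundary}, Topology 33 (1994).
\bibitem{PS} P. Pankka, J. Souto, \emph{Free vs.\ locally free Kleinian groups}, J. Reine Angew. Math. 746 (2019).
\bibitem{Pa} P. Papasoglu, \emph{Uryson width and volume}, Geom. Funct. Anal. 30 (2020).
\bibitem{SW} P. Scott, C. T. C. Wall, \emph{Topological methods in group theory}, in Homological Group Theory, London Math. Soc. Lecture Note Ser. 36 (1979).
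\bibitem{Su1} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. Inst. Hautes \'Etudes Sci. 50 (1979).
\bibitem{Su2} D. Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25 (1987).
\end{thebibliography}
\end{document}
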